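\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pt}{\mathrm{pt}}

\title{The high weight cohomology of $\cM_{g,n}$ below the middle degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
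We prove that, for fixed $k$ and $n$, the weight $2i-k$ part of $H^i(\cM_{g,n};\QQ)$ agrees with the stable cohomology for all $i<3g-O(1)$. We also show that all abelian cycles of positive dimension less than $3g-3$ vanish in the rational homology of the mapping class group.
\end{abstract}

\maketitle

\section{Introduction}

Let $g\ge2$ and $n\ge0$, and let $\cM_{g,n}$ be the moduli space of smooth $n$-pointed complex curves of genus $g$. Its dimension is $d=3g-3+n$, and the weights on $H^i(\cM_{g,n};\QQ)$ lie between $i$ and $\min(2i,2d)$. The top weight $2d$ is computed by a graph complex \cite{CGP21}, and its equivariant Euler characteristic is known \cite{CFGP}. It occurs only in degrees $i\ge d$. Below the middle degree the largest possible weight is $2i$, and one may ask whether the weights near $2i$ are again a source of unstable cohomology.

In the stable range $i\le(2g-2)/3$ the only weight that occurs is $i$. Our main result is that, at any fixed distance from weight $2i$, this vanishing persists to within a bounded distance of the middle degree.

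\begin{theorem}\label{thm:main}
For $g\ge2$ and $n,k\ge0$, we have
\begin{equation}\label{eq:main}
\Gr^W_{2i-k}H^i(\cM_{g,n};\QQ)=0\qquad\text{whenever}\qquad k<i<3g-3-(6k+8)(k+n).
\end{equation}
\end{theorem}

\noindent The omitted case $i=k$ is the pure cohomology. Together with the Madsen--Weiss theorem, this replaces the slope $2/3$ of the stable range by $3$.

\begin{corollary}\label{cor:stable}
The map $\QQ[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n]\to H^*(\cM_{g,n};\QQ)$ is an isomorphism on the graded piece of degree $i$ and weight $2i-k$, unless
\[
3g-3-(6k+8)(k+n)\ \le\ i\ \le\ 3g-3+n+k/2 .
\]
\end{corollary}

\noindent The width of this window is independent of $g$.

\medskip

Our proof begins with the Getzler--Kapranov complex, which computes $\Gr^WH^*(\cM_{g,n};\QQ)$ and is generated by stable graphs with cohomology classes at their vertices. Let $\pi$ be the Torelli map from $\Mb_{g,n}$ to the Satake compactification of $\mathcal A_g$. In Section~\ref{sec:small} we move a cocycle onto the locus of curves whose components all have small genus. This uses the stable range only in degrees up to $k+1$, however large $i$ is. In Section~\ref{sec:switch} we cancel most of the elliptic tails, and in Section~\ref{sec:support} we count dimensions. The outcome is:

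\begin{proposition}\label{prop:support}
Suppose that $g\ge3$ and that $i$ is in the range \eqref{eq:main}. Then every class in $\Gr^W_{2i-k}H^i(\cM_{g,n};\QQ)$ is represented by a cocycle supported on a closed union of strata $T\subset\Mb_{g,n}$ with $\dim\pi(T)<3g-3-i$.
\end{proposition}

\noindent A general linear section of codimension $3g-3-i$ misses $\pi(T)$. By the Lefschetz theorem it also detects all of $H^i$, and Theorem~\ref{thm:main} follows.

When $k=0$ the dependence on $n$ can be removed. Let $\Mod_{g,n}$ be the pure mapping class group. An \emph{abelian cycle} in a group $G$ is the image of a generator of $H_i(\ZZ^i)$ under a homomorphism $\ZZ^i\to G$.

\begin{theorem}\label{thm:abelian}
Let $g\ge2$, $n\ge0$, and $0<i<3g-3$. Then $\Gr^W_{2i}H^i(\cM_{g,n};\QQ)=0$. Moreover, $H_i(A;\QQ)\to H_i(\Mod_{g,n};\QQ)$ is zero for every amenable subgroup $A$. In particular, every abelian cycle in $H_i(\Mod_{g,n};\QQ)$ vanishes.
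\end{theorem}

\begin{theorem}\label{thm:covers}
Let $G\subset\Mod_g$ have finite index, let $\cM_G\to\cM_g$ be the corresponding cover, and let $0<i<2g-3$. Then $\Gr^W_{2i}H^i(\cM_G;\QQ)=0$, and the abelian cycle of any $i$ commuting multitwists in $G$ vanishes in $H_i(G;\QQ)$.
\end{theorem}

\begin{remark}
The bound $3g-3$ in Theorem~\ref{thm:abelian} is attained. In degree $3g-3$ on $\cM_g$, weight $2i$ is the top weight, which is nonzero in $H^6(\cM_3)$, $H^{15}(\cM_6)$, and $H^{27}(\cM_{10})$ \cite{Lo93,CGP21}. For positive $k$ some loss is necessary, since $H^5(\cM_4;\QQ)$ has a class of weight $6$ \cite{To}.
\end{remark}

\begin{remark}
Chan, Galatius, and Payne described the relations among abelian cycles of Dehn twists in the middle degree \cite[\S7]{CGP16}. Theorem~\ref{thm:abelian} treats the degrees below $3g-3$. For $i=1$, the vanishing of multitwists in Theorem~\ref{thm:covers} is due to Putman \cite{Pu} and Bridson \cite{Br}.

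Payne and Willwacher studied the Getzler--Kapranov complex in compactly supported weights $2$ and $11$, using presentations of $H^2(\Mb_{g,n})$ and $H^{11}(\Mb_{g,n})$ \cite{PW2,PW11}. Our argument needs no such presentation. The idea of combining stability with purity on the strata of $\Mb_{g,n}$ goes back to Pikaart \cite{Pi}. Cancellations like the one in Section~\ref{sec:switch} are standard for graph complexes; see for instance \cite{CGV}.
\end{remark}

\begin{remark}
We do not compute the groups inside the window of Corollary~\ref{cor:stable}, and Theorem~\ref{thm:main} says nothing once $k$ exceeds about $\sqrt{g/2}$. We expect that the loss in \eqref{eq:main} can be made linear in $k$, but we have not proved this.
\end{remark}

\section{Preliminaries}

From now on all coefficients are rational. We write $X=\Mb_{g,n}$. A vertex $v$ of a stable graph has \emph{type} $(g_v,n_v)$, where $g_v$ is its genus and $n_v$ is the number of half-edges and legs at $v$. We set $\Mb_\Gamma=\prod_v\Mb_{g_v,n_v}$. A \emph{tail} is a vertex of type $(1,1)$.

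\subsection{The Getzler--Kapranov complex with supports}

For a locally closed substack $Z$ of a smooth Deligne--Mumford stack of dimension $D$, put
\[
h^a(Z)=H^{BM}_{2D-a}(Z)(-D).
\]
This is cohomology with supports in $Z$, and it equals $H^a(Z)$ when $Z$ is open. Its weights are at least $a$. If $Z$ is closed in $Z'$, there is an exact sequence of mixed Hodge structures
\begin{equation}\label{eq:les}
\cdots\to h^a(Z)\to h^a(Z')\to h^a(Z'\smallsetminus Z)\to h^{a+1}(Z)\to\cdots.
\end{equation}
The last map shown is zero if $h^a(Z'\smallsetminus Z)$ is pure of weight $a$.

Let $X_e$ be the stack of curves in $X$ equipped with an ordered list of $e$ distinct nodes. It is smooth and proper of dimension $d-e$. For a locally closed union of strata $Z\subset X$, let $Z_e\subset X_e$ be its preimage, and define
\[
C^{e,a}(Z)=\bigl(h^a(Z_e)\otimes\sgn\bigr)_{S_e}.
\]
The alternating sum of the push-forwards along the $e$ finite maps $Z_e\to Z_{e-1}$ is a differential
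\[
\partial\colon C^{e,a}(Z)\to C^{e-1,a+2}(Z).
\]
Push-forward from closed subsets and restriction to open subsets commute with $\partial$. We say that an element of $C(X)$ is \emph{supported on} a closed subset $T$ if it is in the image of $C(T)$.

\begin{fact}[\cite{De}; see also \cite{GK,CGP21,PW2}]\label{fact:weight}
The cohomology of $C(X)$ at $C^{e,k}(X)$ is $\Gr^W_{2e+k}H^{e+k}(\cM_{g,n})$. The same holds for the complement of any normal crossings divisor in a smooth proper Deligne--Mumford stack. The identification is compatible with restriction to smooth closed substacks transverse to the strata.
\end{fact}

\noindent Thus the group in Theorem~\ref{thm:main} sits at $C^{e,k}(X)$, with $e=i-k\ge1$.

\subsection{Stable cohomology}

\begin{fact}[\cite{Ha,Bo,Lo96,MW}]\label{fact:stable}
The map $\QQ[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_m]\to H^*(\cM_{h,m})$ is an isomorphism in degrees $a\le(2h-2)/3$, for every $m$. In particular, $H^a(\cM_{h,m})$ is pure of weight $a$ in these degrees.
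\end{fact}

\subsection{The Torelli map and its linear sections}

Embed the Satake compactification of $\mathcal A_g$ in some $\PP^N$. The Torelli map extends to a morphism $\pi\colon X\to\PP^N$, which sends a stable curve to the Jacobian of its normalization \cite{Na}. The map $\cM_g\to\PP^N$ has finite fibers.

To a vertex $v$ we assign a \emph{base dimension} $b_v$ and a \emph{fiber dimension} $f_v$:
\[
(b_v,f_v)=\begin{cases}(0,\ n_v-3)&\text{if }g_v=0,\\(1,\ n_v-1)&\text{if }g_v=1,\\(3g_v-3,\ n_v)&\text{if }g_v\ge2.\end{cases}
\]
Let $b(\Gamma)=\sum_vb_v$ and $f(\Gamma)=\sum_vf_v$. The following are immediate.
\begin{enumerate}[(i)]
\item $b(\Gamma)+f(\Gamma)=d-|E(\Gamma)|$.
\item The image of $\Mb_\Gamma$ in $\PP^N$ has dimension at most $b(\Gamma)$.
\item Contracting an edge does not decrease $b$.
\item If $\Gamma$ has an edge, then $f_v=0$ only for vertices of type $(0,3)$ and for tails. Every other vertex has $n_v\le4f_v$.
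\end{enumerate}

\begin{fact}[{\cite[Part II, \S1.2]{GM}}]\label{fact:lefschetz}
Let $V$ be a smooth connected variety, let $\varphi\colon V\to\PP^N$ be a morphism with finite fibers, and let $\Lambda\subset\PP^N$ be a general linear subspace of codimension $j$. Then the pair $(V,\varphi^{-1}\Lambda)$ is $(\dim V-j)$-connected.
\end{fact}

\begin{lemma}\label{lem:lefschetz}
Let $i=e+k<3g-3$, and let $x\in C^{e,k}(X)$ be a cocycle. If $x$ is supported on a closed union of strata $T$ with $\dim\pi(T)<3g-3-i$, then $x$ is a coboundary.
\end{lemma}

\begin{proof}
Choose a general $\Lambda$ of codimension $3g-3-i$, and let $X'=\pi^{-1}\Lambda$ and $\cM'=X'\cap\cM_{g,n}$. Bertini's theorem, applied to each of the stacks $X_0,\dots,X_d$, shows that $X'$ is smooth and transverse to the strata. Since $\Lambda$ misses $\pi(T)$, the cocycle $x$ restricts to zero on $X'$. By Fact~\ref{fact:weight}, its class restricts to zero in $\Gr^WH^i(\cM')$.

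It therefore suffices, by strictness, to show that $H^i(\cM_{g,n})\to H^i(\cM')$ is injective. Let $V$ be the moduli space of smooth unpointed curves with a level $3$ structure. By Fact~\ref{fact:lefschetz}, the pair formed by $V$ and the preimage of $\Lambda$ is $i$-connected. This remains true after pulling back the fiber bundle $\cM_{g,n}\to\cM_g$. So restriction is injective on $H^i$ for the level $3$ covers, and we take invariants under the covering group.
\end{proof}

\section{From stable curves to curves with small components}\label{sec:small}

Fix $k\ge0$. We call an irreducible component of a stable curve \emph{big} if its geometric genus is at least $2k+3$. We call a substack $Z$ of a smooth stack \emph{pure} if $h^a(Z)$ is pure of weight $a$ for all $a\le k+1$. By Fact~\ref{fact:stable}, the open substack $\cM_{h,m}\subset\Mb_{h,m}$ is pure whenever $h\ge2k+3$.

\begin{definition}
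Let $Y_{h,m}\subset\Mb_{h,m}$ be the closed locus of curves with no big component. Write $Y=Y_{g,n}$ and $U=X\smallsetminus Y$.
\end{definition}

The \emph{shape} of a curve in $U$ is the stable graph $\beta$ obtained from its dual graph by contracting every edge that has no big endpoint. We remember which vertices of $\beta$ are big components and call only these vertices big; the others may acquire large genus under the contraction. The curves of shape $\beta$ form a substack
\begin{equation}\label{eq:shape}
Z_\beta=[\widetilde Z_\beta/\Aut(\beta)],\qquad
\widetilde Z_\beta=\prod_{v\text{ big}}\cM_{g_v,n_v}\times\prod_{v\text{ not big}}Y_{g_v,n_v}.
\end{equation}
Let $\mu(\beta)=\sum_{v\text{ big}}(3g_v-3+n_v)$. Under a specialization, either the big factors in \eqref{eq:shape} stay smooth and the shape is unchanged, or one of them degenerates and $\mu$ drops. Hence the loci $U(t)=\{\mu\le t\}$ form a finite filtration of $U$ by closed subsets. Each difference $U(t)\smallsetminus U(t-1)$ is a disjoint union of open and closed pieces $Z_\beta$.

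\begin{lemma}\label{lem:pure}
Every $Y_{h,m}\subset\Mb_{h,m}$ is pure. So are the substacks $(Z_\beta)_e$ and $U_e$ of $X_e$.
\end{lemma}

\begin{proof}
By \eqref{eq:les}, a substack is pure if it has a finite filtration by closed subsets with pure differences. By the K\"unneth formula, products of pure substacks are pure, and so are their finite quotients. Raising the dimension of the ambient stack by $c$ replaces $h^a$ by $h^{a-2c}(-c)$, which also preserves purity.

We prove the first assertion by induction on $\dim\Mb_{h,m}$. The complement $U_{h,m}$ of $Y_{h,m}$ is filtered by pieces of the form \eqref{eq:shape}. Their big factors are pure, and their other factors are pure by induction. So $U_{h,m}$ is pure. By \eqref{eq:les}, the group $h^a(Y_{h,m})$ then injects into $H^a(\Mb_{h,m})$ for $a\le k+1$, and the latter is pure of weight $a$.

A node of a curve of shape $\beta$ is either an edge of $\beta$ or a node of one of the pieces that are not big. Separating the curve at the $e$ listed nodes, we see that $(Z_\beta)_e$ is a disjoint union of finite quotients of products whose factors are spaces $\cM_{h,m}$ with $h\ge2k+3$ and spaces $Y_{h,m}$. It is therefore pure, and hence so is $U_e$.
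\end{proof}

\begin{lemma}\label{lem:acyclic}
The complex $C(Z_\beta)$ is exact at $C^{e,a}(Z_\beta)$ for all $e\ge1$ and all $a$.
\end{lemma}

\begin{proof}
If $\beta$ has no edges, then $Z_\beta=\cM_{g,n}$ and the complex is concentrated in $e=0$. Suppose that $\beta$ has an edge. Form the analogous complex over $\widetilde Z_\beta$; its $\Aut(\beta)$-coinvariants are $C(Z_\beta)$. Over $\widetilde Z_\beta$, each edge of $\beta$ labels a node that is present on every curve. A set of nodes is thus a subset of $E(\beta)$ together with a set of other nodes, and dropping an edge of $\beta$ from the set induces the identity on the underlying space. The complex over $\widetilde Z_\beta$ is therefore a tensor product, in which one factor is the augmented chain complex of the simplex with vertex set $E(\beta)$. That factor is acyclic.
\end{proof}

\begin{proposition}\label{prop:small}
For $e\ge1$, every cocycle in $C^{e,k}(X)$ is cohomologous to the image of a cocycle in $C^{e,k}(Y)$.
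\end{proposition}

\begin{proof}
Suppose that $Z$ is closed in $Z'$, that $Z''=Z'\smallsetminus Z$ has pure preimage in every $X_r$, and that $C(Z'')$ is exact at $(e,k)$. We claim that every cocycle $x\in C^{e,k}(Z')$ is cohomologous to the image of a cocycle in $C^{e,k}(Z)$.

By \eqref{eq:les}, the sequence
\[
0\to C^{r,a}(Z)\to C^{r,a}(Z')\to C^{r,a}(Z'')\to0
\]
is exact for $a\le k+1$, and its first map is injective for $a\le k+2$. Write $x|_{Z''}=\partial y$, and lift $y$ to $\tilde y\in C^{e+1,k-2}(Z')$. Then $x-\partial\tilde y$ comes from an element of $C^{e,k}(Z)$. This element is a cocycle, by injectivity in degree $k+2$. The claim follows.

By Lemmas~\ref{lem:pure} and~\ref{lem:acyclic}, the claim applies to each pair $U(t-1)\subset U(t)$. Induction on $t$ shows that $C(U)$ is exact at $(e,k)$. The claim then applies to $Y\subset X$.
\end{proof}

\section{From decorated graphs to graphs without switches}\label{sec:switch}

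Assume $g\ge3$. For a stable graph $\Gamma$, let $Y_\Gamma=\prod_vY_{g_v,n_v}$. Then
\[
C^{e,*}(Y)=\bigoplus_{|E(\Gamma)|=e}\Bigl(\bigotimes_vh^*(Y_{g_v,n_v})\otimes\det\QQ^{E(\Gamma)}\Bigr)_{\Aut(\Gamma)},
\]
and $\partial$ is the signed sum, over the edges $\epsilon$ of $\Gamma$, of the push-forwards along $Y_\Gamma\to Y_{\Gamma/\epsilon}$.

Components of genus at most one are never big, so $Y_{h,m}=\Mb_{h,m}$ for $h\le1$. We use the basis $1,\pt$ of $H^*(\Mb_{1,1})$ and the basis $1,\delta_{\mathrm{irr}},\delta,\pt$ of $H^*(\Mb_{1,2})$. Here $\delta_{\mathrm{irr}}$ and $\delta$ are the push-forwards of $1$ from $\Mb_{0,4}$ and from $\Mb_{0,3}\times\Mb_{1,1}$, respectively. By a \emph{generator} we mean a graph with ordered edges and a homogeneous class at each vertex, where the classes at vertices of type $(1,1)$ and $(1,2)$ belong to these bases.

\begin{definition}
An \emph{open switch} in a generator is a vertex of type $(0,3)$ that is adjacent to exactly one tail, this tail being decorated by $1$. A \emph{closed switch} is a vertex of type $(1,2)$ that is decorated by $\delta$ and is adjacent to no tail.
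\end{definition}

Contracting the edge between an open switch and its tail produces a closed switch. Every closed switch arises in this way, and the operation has no effect on other switches. We call it \emph{closing} the switch, and its inverse \emph{opening}.

\begin{proposition}\label{prop:switch}
The generators without switches span a subcomplex of $C(Y)$, and its inclusion is a quasi-isomorphism.
\end{proposition}

\begin{proof}
We first check that contracting an edge $\epsilon$ never increases the number of switches. Let $w$ be the vertex produced by the contraction. It is not of type $(0,3)$. If it has type $(1,2)$ and its decoration involves $\delta$, then $\epsilon$ joined a vertex of type $(0,3)$ to a tail decorated by $1$. If moreover $w$ is adjacent to no tail, then we have just closed a switch.

Any other vertex keeps its type, its decoration, and the tails adjacent to it. It gains an adjacent tail only if $w$ is a tail, and then $w$ is decorated by a multiple of $\pt$. This can destroy a switch but cannot create one.

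So the number of switches defines an increasing filtration by subcomplexes. It remains to show that the graded piece with exactly $s\ge1$ switches is acyclic. Its differential is $\partial'+\partial''$. Here $\partial'$ is the sum over all ways of closing a switch. The operator $\partial''$ is the sum of the contractions of those edges that are incident to no switch and whose contraction does not produce a tail adjacent to a switch. This last set of edges is unchanged when a switch is opened or closed.

Let $\eta$ be the sum over all ways of opening a switch, with the new edge placed first. The usual cancellation of signs gives $\partial''\eta+\eta\partial''=0$ and $\partial'\eta+\eta\partial'=s\cdot\mathrm{id}$. Thus $\eta/s$ is a contracting homotopy.
\end{proof}

\section{The support of a graph without switches}\label{sec:support}

\begin{lemma}\label{lem:count}
Let $g\ge3$ and $e\ge1$, and suppose that $j=3g-3-e-k$ exceeds $(6k+8)(k+n)$. Let $\Gamma$ be the graph of a nonzero generator of $C^{e,k}(Y)$ without switches. Then the image of $Y_\Gamma$ in $\PP^N$ has dimension less than $j$.
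\end{lemma}

\begin{proof}
Let $\Gamma'$ be the dual graph of a curve in the image of $Y_\Gamma$. It contracts onto $\Gamma$; say it has $c$ additional edges. It suffices to show that $b(\Gamma')<j$, so suppose that $b(\Gamma')\ge j$. Then also $b(\Gamma)\ge j$. Since $d-e=j+k+n$, we get
\[
f(\Gamma)\le k+n\qquad\text{and}\qquad f(\Gamma')\le k+n-c .
\]
We bound $b(\Gamma')$ by dividing the vertices of positive genus of $\Gamma'$ into four classes. Note that a tail of $\Gamma'$ is either attached by one of the additional edges, or is already a tail of $\Gamma$. Also, no two tails are adjacent, because $g\ge3$.

\begin{enumerate}
\item \emph{Vertices that are not tails.} Each has $f_v\ge1$, so there are at most $k+n-c$ of them. Each has genus at most $2k+2$, and so $b_v\le6k+3$.

\item \emph{Tails attached by an additional edge.} There are at most $c$ of these.

\item \emph{Tails of $\Gamma$ whose neighbor in $\Gamma$ is not of type $(0,3)$.} Such a neighbor $v$ has $n_v\le4f_v$. So there are at most $4(k+n)$ of these tails.

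\item \emph{Tails of $\Gamma$ whose neighbor in $\Gamma$ has type $(0,3)$.} Suppose that this neighbor is adjacent to $t$ tails. If $t=1$, the tail is decorated by $\pt$, since there is no switch. If $t\ge2$, at most one of the tails is decorated by $1$. Otherwise, exchanging two such tails would preserve the decorations and transpose two edges, and the generator would be zero. In either case at least half of the $t$ tails are decorated by $\pt$. The decorations have total degree $k$ and $\pt$ has degree $2$, so this class contains at most $k$ tails.
\end{enumerate}
Each tail has $b_v=1$. Adding up, we find
\[
b(\Gamma')\le(6k+3)(k+n-c)+c+4(k+n)+k\le(6k+8)(k+n)<j,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:support}]
Let $e=i-k$. By Fact~\ref{fact:weight} and Propositions~\ref{prop:small} and~\ref{prop:switch}, the given class is represented by the image of a cocycle in $C^{e,k}(Y)$ that is a linear combination of nonzero generators without switches. Let $T\subset X$ be the union of the images of the corresponding $Y_\Gamma$, and apply Lemma~\ref{lem:count}.
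\end{proof}

\section{Conclusion}

For $g\ge3$, Theorem~\ref{thm:main} follows by combining Proposition~\ref{prop:support} with Lemma~\ref{lem:lefschetz}. For $g=2$ the range \eqref{eq:main} is empty unless $k=n=0$. That case is contained in Theorem~\ref{thm:abelian}, which is proved independently below. \qed

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
The polynomial ring is pure, so it contributes only when $i=k$. Suppose first that $i\ne k$; we must show that $\Gr^W_{2i-k}H^i(\cM_{g,n})$ vanishes. If $i<k$, this holds because $2i-k<i$. If $i>d+k/2$, it holds because $2i-k>2d$. The remaining case is Theorem~\ref{thm:main}.

Now let $i=k$. If $i$ lies below the window, then $3k\le2g-2$, and Fact~\ref{fact:stable} applies. The case in which $i=k$ lies above the window has $k>2d$. We exclude it from the statement, which is to be read for $0\le k\le2d$; larger $k$ do not occur in the cohomology of $\cM_{g,n}$.
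\end{proof}

\section{Weight $2i$ and abelian cycles}

Identifying coinvariants with invariants, we view an element of $C^{i,0}(X)$ as an alternating locally constant function $r$ on $X_i$. It is a cocycle when its push-forward to $H^2(X_{i-1})$ along the map forgetting the last node vanishes.

A class $u\in H^i(\cM_{g,n})$ determines such a function by iterated residues, and this function represents the image of $u$ in $\Gr^W_{2i}$ \cite{De}. Its value at a curve with $i$ listed nodes is the value of $u$ on the small torus linking the corresponding stratum. That torus is the abelian cycle of the Dehn twists about the $i$ vanishing cycles. Hence $\Gr^W_{2i}H^i$ is dual to the span of the abelian cycles of Dehn twists about $i$ disjoint curves. The same is true on a finite cover, with powers of Dehn twists.

\begin{lemma}\label{lem:genus}
For $i\ge1$, a cocycle $r\in C^{i,0}(X)$ vanishes on every graph with a vertex of positive genus.
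\end{lemma}

\begin{proof}
Let $\Gamma$ be such a graph, and order its edges so that the last one, $\epsilon$, meets a vertex of positive genus. Contracting $\epsilon$ gives a vertex of some type $(h,m)$ with $h\ge1$. Pull the cocycle condition back along the \'etale map $\Mb_{\Gamma/\epsilon}\to X_{i-1}$, and take the K\"unneth component in $H^2(\Mb_{h,m})$. We obtain a linear relation among the boundary divisors of $\Mb_{h,m}$, in which the coefficient of the divisor given by $\epsilon$ is a positive multiple of $r(\Gamma)$. The space of all such relations is $\Gr^W_2H^1(\cM_{h,m})$. It is zero, because $\Mod_{h,m}$ has finite abelianization for $h\ge1$ \cite[\S5.1]{FM}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
By Lemma~\ref{lem:genus}, a cocycle in $C^{i,0}(X)$ is supported on the locus of curves with only rational components. The map $\pi$ sends this locus to a point. Lemma~\ref{lem:lefschetz} gives $\Gr^W_{2i}H^i(\cM_{g,n})=0$, and so all abelian cycles of $i$ disjoint Dehn twists vanish.

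An amenable subgroup $A$ is virtually abelian \cite{Mc}. Its rational homology is a quotient of that of any finite index subgroup, so we are free to pass to one. By \cite{BLM}, we may then assume that $A$ lies in an abelian group generated by the Dehn twists about a multicurve and by mapping classes $\phi_1,\dots,\phi_s$ supported on distinct complementary components $R_1,\dots,R_s$. The rational homology of this group is spanned by abelian cycles of these generators.

Let $\Mod(R_t)$ be the mapping class group of $R_t$ fixing its boundary and punctures. Each of our cycles is the image of a cross product of degree one classes under the homomorphism
\[
\ZZ^{\ell}\times\Mod(R_1)\times\dots\times\Mod(R_s)\to\Mod_{g,n},
\]
where $\ell$ is the number of curves in the multicurve. Since $\Mod(R_t)$ is generated by Dehn twists, the class of $\phi_t$ in $H_1(\Mod(R_t))$ is a linear combination of classes of Dehn twists. By multilinearity, each cycle is a linear combination of abelian cycles of disjoint Dehn twists, and is therefore zero.
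\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covers}]
The cohomology of $\cM_G$ injects into that of any further finite cover, so we may assume that $G$ lies in the level $3$ subgroup. Then $\cM_G$ is a smooth connected variety. Let $j=3g-3-i$, so that $j>g$. Let $\Lambda$ be general of codimension $j$, and let $X'\subset\Mb_g$ and $\cM_G'\subset\cM_G$ be its preimages. By Fact~\ref{fact:lefschetz}, $H^i(\cM_G)$ injects into $H^i(\cM'_G)$.

Suppose that $X'$ meets the closed stratum of a graph $\Gamma$ with $i$ edges. This stratum has dimension $j$, so $b(\Gamma)=j$ and $f(\Gamma)=0$. Then every vertex is a tail or has type $(0,3)$, and $b(\Gamma)$ is the number of tails. That number is at most $g$, a contradiction. So no point of $X'$ lies on $i$ branches of the boundary.

The normalization of $X'$ in $\cM'_G$ is a compactification of $\cM_G'$. Locally it is a quotient of a polydisc by a finite group, and its boundary is the image of fewer than $i$ coordinate hyperplanes. The weight spectral sequence for such compactifications \cite[\S1]{St} shows that $H^i(\cM'_G)$ has no part of weight $2i$. Hence neither does $H^i(\cM_G)$.

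Finally, commuting multitwists are supported on a common multicurve. Their abelian cycle is therefore a rational combination of abelian cycles of powers of disjoint Dehn twists, and so it vanishes.
\end{proof}

\end{document}
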